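\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\ass}[2]{\vskip0.3cm\noindent{\bf {#1}}. {\sl {#2}}\vskip0.3cm\noindent}
\newcommand{\F}{{\bf F}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Ga}{{\mathbb G}_a}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{A bound for the multiplicities of spherical pairs which does not depend on the local field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $R$ be a finitely generated commutative ring, $G$ a reductive group scheme over $R$ with connected fibres, and $H$ a closed subgroup scheme of $G$. We assume that, for every homomorphism $R\to{\mathbb C}$, the group $H_{\mathbb C}$ is spherical in $G_{\mathbb C}$: a Borel subgroup has an open orbit, or equivalently finitely many orbits, on $G_{\mathbb C}/H_{\mathbb C}$. Local fields are non-archimedean, of arbitrary characteristic. Representations and characters are smooth and complex. Our aim is the following statement.

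\ass{Theorem 1}{There is an integer $C$ with the following property. Let $F$ be a local field of residue characteristic $>C$, with a homomorphism $R\to F$. Let $\pi$ be an irreducible representation of $G(F)$ and $\chi$ a character of $H(F)$. Then $\dim\Hom_{H(F)}(\pi,\chi)\leq C$.}

The proof also gives a version for varieties.

\ass{Theorem 2}{Let $X$ be a $G$-scheme of finite type over $R$ such that, for every $R\to{\mathbb C}$, a Borel subgroup has finitely many orbits on $X({\mathbb C})$. There is an integer $C$ such that $\dim\Hom_{G(F)}(\pi,C^\infty(X(F)))\leq C$ for all $F$ and $\pi$ as in Theorem 1.}

For the pair $(SO(n+1)\times SO(n),SO(n))$ in characteristic zero, the multiplicities are at most $1$ by [W], which follows [AGRS]. That proof rests on an anti-involution which is not available in general, and the bound $1$ already fails for spin groups. Aizenbud and Avni conjectured that every spherical variety has a bound independent of both the representation and the field ([AA2] 1.1). Theorem 2 is their conjecture for local fields of large residue characteristic. The analogue for finite fields is proved in [AA1] and [S], and the archimedean one in [KO]. Over a $p$-adic field, each multiplicity is known to be finite for symmetric spaces [De] and for wavefront varieties under split groups [SV]. The closest earlier results are the uniform bounds for symmetric pairs of compact $p$-adic groups [AA2] and of reductive $p$-adic groups [Da]. Here the spherical subgroup and the character are arbitrary, and the constant depends neither on the residue field nor on the ramification. The fields ${\mathbb F}_q((t))$ are included.

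As in [HM], we bound the multiplicity of a supercuspidal representation by a sum over double cosets. Each term is a multiplicity for a finite Jacobi group. We show that it satisfies an isotropy condition of the kind studied in [AG], and we bound it using ideas from [R] and [S]. The double cosets which contribute lie along Knop's flats [Kn], and a symmetry argument shows that there are few of them. In positive characteristic there is no exponential, and Lemma 1 takes its place.

\bigskip

We fix a non-principal ultrafilter on ${\mathbb N}$ and local fields $F_n$ whose residue characteristics $p_n$ tend to infinity. Their ultraproduct $\F$ is a henselian valued field. Its value group is an ultrapower of ${\mathbb Z}$ and its residue field $k$ is an ultraproduct of finite fields. Both $\F$ and $k$ have characteristic zero. We extend the valuation $\val$ to an algebraic closure $\bar\F$. We write $\oo$ and $\pp$ for the valuation ring and the maximal ideal of $\bar\F$, or of a valued extension when one is under discussion. A bar over an integral element denotes its reduction.

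An internal object is a sequence of objects indexed by $n$, taken modulo the ultrafilter. We call it irreducible, supercuspidal, pro-$p$, etc.\ if its terms are so. Representations of groups of rational points over $\F$ or $k$ are always internal. We write $p=(p_n)$, and $q$ for the internal cardinality of $k$. An internal number is finite if it is bounded by an ordinary integer, and $O(a)$ denotes a finite multiple of $a$. Recall that a countable internal set is finite, and that an internal function whose values are all finite is bounded.

Algebraic groups and varieties over $\F$ or $k$ are meant in the ordinary sense. They have models for almost all $n$. A finite extension of $\F$ is an ultraproduct of extensions of one fixed degree, which is prime to $p$. In particular $\F$ and $k$ have only finitely many extensions of each degree. By [BS],

(1) the rational points of a homogeneous space under a linear algebraic group over $\F$ or $k$ form finitely many rational orbits.

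\ass{Theorem 1'}{Let $G$ be a connected reductive group over $\F$, $H$ a spherical subgroup, $\pi$ an irreducible representation of $G(\F)$ and $\chi$ a character of $H(\F)$. Then $\dim\Hom_{H(\F)}(\pi,\chi)$ is finite.}

We first deduce Theorems 1 and 2. If Theorem 1 fails, choose a counterexample for each $C=n$ and take the ultraproduct. The image of $R$ in $\F$ embeds in ${\mathbb C}$, so $H_\F$ is spherical, and Theorem 1' is contradicted. For Theorem 2 we do the same. By (1), $X(\F)$ has finitely many $G(\F)$-orbits. A map $\pi\to C^\infty(X(\F))$ is determined by its evaluations at one point of each orbit. These are linear forms invariant under spherical subgroups. $\square$

\bigskip

We turn to Theorem 1'. Fix an additive character $\psi$ of $\F$ which is trivial on $\pp\cap\F$ and not on $\oo\cap\F$. It induces a character of $k$. We shall use the following fact.

(2) Let $H$ be a connected linear group over $\F$. On topologically unipotent elements, every character $\chi$ of $H(\F)$ agrees with a character of $(H/H_{der})(\F)$.

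Indeed, the rational points of the unipotent radical of $H_{der}$ are products of commutators of $H(\F)$. The group of points of a simply connected almost simple group over a local field is perfect, unless it is some $SL_1(D)$, whose abelianization has order prime to $p$ for $p$ odd. So $\chi^m$ is trivial on $H_{der}(\F)$ for an internal integer $m$ prime to $p$. It remains to take the $m$-th root of $\chi^m$ on the topologically unipotent elements of $(H/H_{der})(\F)$, and to extend it.

\ass{Proposition}{It suffices to prove Theorem 1' when $\pi$ is supercuspidal, $H$ is connected, $X=G/H$ is quasi-affine, and there is a homomorphism $b:H\to\Ga$ such that $\chi=\psi\circ b$ on topologically unipotent elements.}

Proof. Write $\pi$ as a quotient of the representation induced from an irreducible supercuspidal representation $\sigma$ of the Levi quotient of a parabolic subgroup $P$. By (1), $P(\F)\backslash G(\F)/H(\F)$ is finite. The filtration by these double cosets bounds our multiplicity by a finite sum of terms $\dim\Hom_{H_g(\F)}(\sigma,\chi_g)$. Here $H_g$ is the image of $P\cap gHg^{-1}$ in the Levi quotient and $\chi_g$ is a character. The group $H_g$ is spherical, because a Borel subgroup of $P$ has finitely many orbits on $PgH/H$. We may thus assume $\pi$ supercuspidal, and clearly also $H$ connected.

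The group $H/H_{der}$ is the product of a torus $D$ and a vector group. So (2) gives a character $\chi_D$ of $D(\F)$ and a homomorphism $b$. Replace $G$ by $G\times D$, $H$ by the graph of $H\to D$, $\pi$ by $\pi\boxtimes\chi_D^{-1}$ and $\chi$ by $\chi\chi_D^{-1}$. The pair is still spherical and the multiplicity is unchanged. Every algebraic character of $H$ now extends to $G$. By Chevalley's theorem, $H$ is then the stabilizer of a vector, and $X$ is quasi-affine. $\square$

\bigskip

We keep these assumptions from now on. We need two tools about valued fields. The first is Robinson's elimination of quantifiers for an algebraically closed, non-trivially valued field $L$. It implies that a system of equations and valuation inequalities over $L$ which has a solution in a valued extension has one in $L$. Call Gauss point an integral point $(u_1,\dots,u_m)$, over an extension, whose reductions are algebraically independent over the residue field of $L$. Robinson's theorem also implies that a first-order property which holds at a Gauss point holds at every integral point of $L^m$ whose reduction avoids a certain hypersurface. The second tool is the following.

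(3) Let $L$ be a valued field of residue characteristic zero and $\partial$ a derivation such that $\val(\partial a)\geq\val(a)$ for all $a$. Then the same inequality holds on every valued algebraic extension of $L$.

Indeed, $\partial$ preserves the valuation ring, hence its strict henselization, which has the same value group. Above the latter, a finite extension is a tower of extensions $L'(a^{1/\ell})$, where $\ell$ is prime and does not divide $\val(a)$. The non-zero terms of a sum $\sum_{j<\ell}a_ja^{j/\ell}$ then have distinct valuations, and (3) follows.

\bigskip

By [F] Theorem 8.1, which holds in every characteristic, $\pi$ comes from the construction of [Y]. This gives $\F$-subgroups
$$T\subset M=G^0\subsetneq G^1\subsetneq\dots\subsetneq G^d=G,$$
where $T$ is a maximal torus, the $G^i$ are Levi subgroups over $\bar\F$, and the centre of $M$ is anisotropic modulo that of $G$. It also gives a vertex $y$ of the building of $M$, which lies in the apartment of $T$ over a splitting field, numbers $0<r_0<\dots<r_{d-1}$, and a character $\phi$ of $M(\F)$, the product of Yu's characters. For a root $\alpha$ of $T$, put $r_\alpha=0$ if $\alpha$ is a root of $M$, and $r_\alpha=r_i$ if $\alpha$ is a root of $G^{i+1}$ but not of $G^i$. Let $Z$ be the maximal split central torus of $G$.

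Modulo the centre, $y$ is an isolated Galois-fixed point of an intersection of walls, so its coordinates have finite denominators. Hence there is a finite Galois extension $E/\F$ which splits $T$, over which $y$ is hyperspecial, and which contains elements $\delta_i$ of valuation $r_i/2$. We use the Chevalley model of $G$ attached to $y$, with root vectors $e_\alpha$. Put $\delta_\alpha=\delta_i$ if $r_\alpha=r_i$, and $\delta_\alpha=1$ if $r_\alpha=0$.

Let $T(1+\pp)$ be the kernel of reduction in $T(\oo)$. For $z\in\bar\F$ and $t\in T(1+\pp)$ defined over an extension of degree $m$ of $\F$, put
$$\psi(z)=\psi(m^{-1}\mathrm{trace}(z)),\qquad\Theta(t)=\phi(\mathrm{Norm}(t)^{1/m}).$$
These are Galois-invariant characters. For $\gamma\in X_*(T)$, let $r(\gamma)$ be the largest value of $\val(z)$ for $z\in\pp$ such that $\Theta(\gamma(1+z))\neq1$, and $r(\gamma)=0$ if there is no such $z$. By (2) and the genericity of Yu's characters, $r(\alpha^\vee)=r_\alpha$ for every root (compare [Kal] 3.6). In particular $\Theta$ factors through $M/M_{der}$. Using Teichm\"uller representatives in this torus, we extend it to a character of $M(\oo)$ which is trivial on $M_{der}(\oo)$.

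The sets $\{\gamma;\ r(\gamma)\leq r\}$ are saturated subgroups of $X_*(T)$, so they form a finite flag. Fix a basis $(\gamma_j)$ adapted to it. Let $\log_N$ be the logarithm truncated in degree $N$. There is $\xi\in\mathfrak t^*(\F)$, viewed as an additive map $X_*(T)\to E$, which vanishes when $r(\gamma)=0$ and satisfies
$$(4)\qquad\Theta(\gamma(1+z))=\psi\big(\xi(\gamma)\log_N(1+z)\big)\quad\text{for }z\in\pp,\ N\in{\mathbb N},\ N\val(z)>r(\gamma).$$
To see this, note that $\log_{p-1}$ identifies the multiplicative and additive groups of $E$ of level $>r/p$, modulo level $>r$. This defines $\xi(\gamma_j)$. We extend by additivity and average over the Galois group, which preserves (4). The formula passes from $E$ to $\bar\F$ by taking norms. It implies $\val\xi(\gamma)=-r(\gamma)$ if $r(\gamma)>0$. We extend $\xi$ by zero on the root spaces, and it is then fixed by $M$.

\bigskip

Let ${\cal K}$ be the flat affine group scheme whose points in a flat $\oo$-algebra are the points of $G$ which lie in $G^i$ modulo $\delta_i$, for all $i<d$. Its ring is obtained by adjoining the equations of $G^i$ divided by $\delta_i$. It is smooth, with Lie algebra
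$$\Lambda=\mathfrak t(\oo)\oplus\bigoplus_\alpha\oo\,\delta_\alpha e_\alpha.$$
Put $K={\cal K}(\oo)$ and let $K_+$ be the kernel of $K\to{\cal K}(\bar k)$. Both are Galois-stable. Choose opposite parabolic subgroups with Levi factor $M$. Each $g\in K$ is uniquely $u^-mu^+$, with $m\in M(\oo)$ and $u^\pm=\exp(v^\pm)$, where $v^\pm\in\Lambda$ lie in the two nilradicals. For $g\in K_+$ put $\theta(g)=\Theta(m)$.

For a convex subgroup $\Delta$ of $\val(\bar\F^\times)$, let $\oo_\Delta\supset\oo$ and $\pp_\Delta\subset\pp$ be the ring and the maximal ideal of the valuation taken modulo $\Delta$. By Chevalley's relations, the elements of $\exp(\pp_\Delta\delta_\alpha e_\alpha)$ and $\alpha^\vee(1+\delta_\alpha^2\pp_\Delta)$ generate a normal subgroup of ${\cal K}(\oo_\Delta)$. Its toral part is $\prod_\alpha\alpha^\vee(1+\delta_\alpha^2\pp_\Delta)$, on which $\Theta$ is trivial, and $T(1+\pp_\Delta)$ is central modulo this subgroup. Hence

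(5) $\theta$ is a Galois-invariant character of $K_+$; for every $\Delta$, its restriction to the kernel of ${\cal K}(\oo_\Delta)\to{\cal K}(\oo_\Delta/\pp_\Delta)$ is invariant under ${\cal K}(\oo_\Delta)$.

Let $c$ be the generator of the Lie algebra of $\Ga$. In the Lie algebra of $G\times\Ga$, consider the lattice
$$\mathfrak L=\{Y+zc;\ Y\in\Lambda,\ z+\xi(Y)\in\oo\}.$$
It is a Lie ring, stable under $K$. If $\alpha,\beta$ are not roots of $M$, the bracket $[\delta_\alpha e_\alpha,\delta_\beta e_\beta]$ is zero modulo $\pp\mathfrak L$ for $\alpha+\beta\neq0$, and is a unit multiple of $c$ modulo $\pp\mathfrak L$ for $\alpha+\beta=0$. So $\mathfrak L/\pp\mathfrak L$ is the Lie algebra $\mathfrak j=\mathfrak m\oplus V\oplus\bar kc$ of a Jacobi group
$$J=M\ltimes\mathrm{Heis}(V)$$
over $\bar k$. Here $V$ is the symplectic space spanned by these $\delta_\alpha e_\alpha$, and $\mathfrak m$ is embedded by $Y\mapsto Y-\xi(Y)c$. We write $\Ga$ for the centre of the Heisenberg group. The special fibre of ${\cal K}$ is $J/\Ga=M\ltimes V$.

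The Galois group of $\F$ acts semi-linearly on $J$, and inertia acts through a finite group of algebraic automorphisms. If $S\subset J$ is Galois-stable, we write $S_0$ for the identity component of the fixed points of inertia in $S$. It is a group over $k$. Thus $J_0=M_0\ltimes\mathrm{Heis}(V_0)$, where $M_0$ is the reductive quotient of the parahoric subgroup of $M(\F)$ at $y$. Its maximal split central torus is the reduction $\bar Z$ of $Z$. The inverse image of $(M_0\ltimes V_0)(k)$ in $K\cap G(\F)$ is Yu's group
$$K^0=M(\F)_{y,0}\,G^1(\F)_{y,r_0/2}\cdots G^d(\F)_{y,r_{d-1}/2}.$$
All we retain from his construction ([Y] section 4) is this: $\pi$ contains an irreducible representation $\tau=\rho\otimes\kappa$ of $K^0$ on which $K_+\cap G(\F)$ acts by $\theta$, where $\rho$ is inflated from a cuspidal representation of $M_0(k)$.

\bigskip

We want to view $\tau$ as a representation of $J_0(k)$. By Kaplansky's theorem, $\bar\F$ embeds in the field ${\bf L}$ of Hahn series with the same residue field and value group. In ${\bf L}$, power series can be evaluated on $\pp$. Let $\mathfrak N\subset\mathfrak L$ be the inverse image of $V\oplus\bar kc$. Over ${\bf L}$, the Campbell-Hausdorff series converges on $\mathfrak N$. So $\exp(\mathfrak N)$ is a subgroup of $G({\bf L})\times{\bf L}$, and $\exp(Y)\mapsto\exp(\bar Y)$ is a homomorphism onto the Heisenberg group. It is $M(\oo)$-equivariant, and it extends to a homomorphism
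$$\iota:M_{der}(\oo)\exp(\mathfrak N)\to J(\bar k).$$
The same argument, applied to the inverse image of the Lie algebra of a maximal unipotent subgroup of $J$, gives

(6) $\iota(\exp Y)=\exp(\bar Y)$ for every $Y\in\mathfrak L$ with nilpotent reduction.

Consider the elements of $K$ of the form $g=u^-mtu^+$, with $m\in M_{der}(\oo)$ and $t=\prod_j\gamma_j(1+z_j)$, $z_j\in\pp$. The domain of $\iota$ consists of the pairs $(g,z)$ with $g$ of this form and $z+\xi(\log t)\in\oo$. We have
$$\iota(g,z)=\exp(\bar v^-)\,\bar m\,\exp(\bar v^+)\,\exp\big(\overline{(z+\xi(\log t))}\,c\big).$$
We call $g$ linear if there is $N\in{\mathbb N}$ such that $N\val(z_j)>r(\gamma_j)$ for all $j$. In that case $\xi(\log t)$ is given modulo $\pp$ by a polynomial in the $z_j$. If moreover $g$ is defined over $\bar\F$, then $\Theta(t)=\psi(\xi(\log t))$ by (4).

Let $T_\Delta$ be the subtorus generated by the $\gamma$ with $r(\gamma)\in\Delta$. The fibre of ${\cal K}$ over $\oo_\Delta/\pp_\Delta$ is the semi-direct product of a vector group and of one of the $G^i$, whose coroots lie in $T_\Delta$. So this fibre has a homomorphism $a_\Delta$ to $T/T_\Delta$ which extends the projection of $T$. An element $g$ as above is linear if and only if $a_\Delta(g)=1$ for all $\Delta$: for sufficiency, take the convex subgroup generated by $\val(z_j)$. Hence the linear elements form a normal subgroup of $K$, which generates $K$ together with $T(\oo)$.

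Let $\tilde J$ be obtained from $J(\bar k)$ by adjoining the non-zero internal complex numbers to its centre and identifying $\exp(uc)$ with $\psi(u)$. Over $\bar\F$, define $j:K\to\tilde J$ by
$$j(u^-mu^+)=\Theta(m)\exp(\bar v^-)\,\bar m\,\exp(\bar v^+).$$
For linear $g$ we have $\iota(g,z)=j(g)\psi(z)$. Also $j$ is multiplicative under left and right translation by $T(\oo)$. So $j$ is a homomorphism. It equals $\theta$ on $K_+$. Consequently $\tau=\bar\tau\circ j$, where $\bar\tau$ is an irreducible representation of $J_0(k)$ on which $\Ga(k)$ acts by $\psi$.

\bigskip

For a point $x$ of $X$, we define the stabilizer $H_x$ and the homomorphism $b_x$ by conjugation. We also write $b_x$ for its differential. Let $\s_x\subset\mathfrak j$ be the reduction of
$$\mathfrak L\cap\{Y-b_x(Y)c;\ Y\in\mathfrak h_x\}.$$
It is a subalgebra of dimension $\dim H$. For $x\in G(\F)/H(\F)$, we also have a character $\chi_x$, and we put $m(x)=\dim\Hom_{K^0\cap H_x(\F)}(\tau,\chi_x)$. Since $\tau$ generates $\pi$,
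$$(7)\qquad\dim\Hom_{H(\F)}(\pi,\chi)\leq\sum_{x\in K^0Z(\F)\backslash G(\F)/H(\F)}m(x).$$
We are going to show that each term is finite, and then that only finitely many are non-zero.

\ass{Lemma 1}{Suppose $m(x)\neq0$. Then $\s_x$ is the Lie algebra of a connected Galois-stable subgroup $S$ of $J$ with $S\cap\Ga=1$. There is a character $\epsilon$ of $S_0(k)$, trivial on unipotent elements, such that $m(x)\leq\dim\Hom_{S_0(k)}(\bar\tau,\epsilon)$.}

Proof. Let $E'\supset E$ be a finite Galois extension of $\F$. The character $\theta\cdot(\psi\circ b_x)^{-1}$ of the pro-$p$ group $H_x(E')\cap K_+$ is invariant under $\mathrm{Gal}(E'/\F)$, whose order is prime to $p$. It is trivial on the fixed points because $m(x)\neq0$, so it is trivial. Thus $\theta=\psi\circ b_x$ on $H_x(\bar\F)\cap K_+$.

Let ${\cal H}$ be the closure of $H_x$ in ${\cal K}$. It is flat and of finite type over a valuation ring, hence finitely presented. Its fibres have characteristic zero, so it is smooth, with Lie algebra $\mathfrak h_x\cap\Lambda$. Fix $\Delta$. By [SGA3] XI 4.2 and 5.2 and Hensel's lemma, a cocharacter of the fibre of ${\cal H}$ over $\oo_\Delta/\pp_\Delta$ lifts to a cocharacter $\lambda$ of ${\cal H}$ over $\oo_\Delta$, and $\lambda$ is conjugate under ${\cal K}(\oo_\Delta)$ to some $\gamma\in X_*(T)$. For $z\in\pp_\Delta$, (5) gives
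$$\Theta(\gamma(1+z))=\theta(\lambda(1+z))=\psi(b_x(\lambda(1+z)))=1.$$
Therefore
$$(8)\qquad r(\gamma)\in\Delta.$$
It follows that $a_\Delta$ has finite image on this fibre of ${\cal H}$. Now let $h\in H_x({\bf L})\cap K$ have unipotent reduction. Then $a_\Delta(h)$ has finite order and is congruent to $1$ modulo $\pp$, so it equals $1$. This holds for all $\Delta$, so $h$ is linear.

Suppose $c\in\s_x$. Choose $u\in k$ with $\psi(u)\neq1$, and $Y\in\mathfrak h_x$ such that $Y-b_x(Y)c$ reduces to $uc$. By (6), $h=\exp(Y)$ is an element of $H_x({\bf L})\cap K_+$ for which $\xi(\log t)-b_x(h)$ reduces to $u$. It is linear. For a fixed $N$, these conditions on $h$ are equations and valuation inequalities. So there is such an $h$ over $\bar\F$. It satisfies $\theta(h)\psi(-b_x(h))=\psi(u)\neq1$, which is impossible. Thus $c\notin\s_x$, and $\s_x$ projects isomorphically onto the Lie algebra of the special fibre ${\cal H}_{\bar k}$.

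For $\Delta=0$, (8) gives $\xi(\gamma)=0$. So $d\lambda$ lies in $\mathfrak L$ and reduces to the differential of a cocharacter of $J$. Hence $\s_x$ is spanned by nilpotent elements and differentials of cocharacters. It is therefore the Lie algebra of a connected group $S$. This group is Galois-stable and maps isomorphically onto the identity component of ${\cal H}_{\bar k}$.

Each $s\in S_0(k)$ comes from an element $h\in H_x(\F)\cap K^0$: lift over $E$ by smoothness, and use that $H_x(E)\cap K_+$ is a pro-$p$ group to obtain a Galois-invariant lift. Write $j(h)\chi_x(h)^{-1}=s\,\epsilon(h)^{-1}$, where $\epsilon(h)$ is a scalar. Then $\epsilon$ is a character. Suppose $s$ unipotent. Then $h$ is linear and topologically unipotent, and $h=\exp(Y)$ over ${\bf L}$ with $Y\in\mathfrak h_x\cap\Lambda$. Since $c\notin\s_x$, the element $Y-b_x(Y)c$ lies in $\mathfrak L$. By (6),
$$j(h)\chi_x(h)^{-1}=\iota(h,-b_x(h))=s.$$
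So $\epsilon$ depends only on $s$ and is trivial on unipotent elements. The inequality follows. $\square$

\bigskip

Let $c^*$ be the linear form on $\mathfrak j$ which is $1$ on $c$ and $0$ on $\mathfrak m\oplus V$. Let $\mathfrak j^*_1=\{\nu\in\mathfrak j^*;\ \nu(c)=1\}$. The map $(v,e)\mapsto\exp(v)(c^*+e)$ is an isomorphism from $V\times\mathfrak m^*$ onto $\mathfrak j_1^*$. So the coadjoint orbits of $J$ in $\mathfrak j^*_1$ correspond to those of $M$ in $\mathfrak m^*$. An element $\eta\in\xi+\Lambda^*$, extended by $\eta(c)=1$, is integral on $\mathfrak L$ and has a reduction $\bar\eta\in\mathfrak j_1^*$.

Fix a Borel subgroup $B\supset T$ of $G$, with nilradical $\mathfrak n$. Hensel's lemma and the properness of the flag variety of $M$ give the following, over any algebraically closed valued extension of $\bar\F$.

(9) Every element of $\xi+\Lambda^*$ is conjugate under $K$ to some $\xi+e$, where $e\in\mathfrak m^*(\oo)$ vanishes on $\mathfrak n$.

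Put ${\cal P}_x=\{\eta\in\mathfrak g^*;\ \eta_{|\mathfrak h_x}=b_x\}$. If $c\notin\s_x$, then ${\cal P}_x\cap(\xi+\Lambda^*)$ is an affine space over $\oo$ of dimension $\dim X$. Its reduction is $\s_x^\perp\cap\mathfrak j_1^*$.

We say that a subalgebra $\s\subset\mathfrak j$ has property (I) if, for every coadjoint orbit ${\cal O}\subset\mathfrak j^*_1$, the variety ${\cal O}\cap\s^\perp$ is isotropic for the symplectic form $\omega_{\cal O}$ of ${\cal O}$.

\ass{Lemma 2}{If $m(x)\neq0$, then $\s_x$ has property (I).}

Proof. Let $\nu$ be the generic point of a component of ${\cal O}\cap\s_x^\perp$, of dimension $m$. Let $L$ be a valued algebraic closure of $\bar\F(u_1,\dots,u_m)$, where $u$ is a Gauss point. We identify its residue field with an algebraic closure of $\bar k(\nu)$. The derivations $\partial_i=\partial/\partial u_i$ satisfy (3). It suffices to show that $\omega_{\cal O}(\partial_1\nu,\partial_2\nu)=0$.

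Lift $\nu$ to $\eta\in{\cal P}_x\cap(\xi+\Lambda^*)$ over $L$. Write $\eta=g\eta'$, with $g\in K$ and $\eta'=\xi+e$ as in (9). Let $\nu'$ be the reduction of $\eta'$ and $t=\eta'_{|\mathfrak t}$. The reduction of $t-\xi$ is determined by ${\cal O}$ up to the Weyl group, so it is defined over $\bar k$. Hence $\partial_it\in\pp\,\mathfrak t^*(\oo)$.

We compute the differential of the $1$-form $\vartheta=\langle\eta,dg\,g^{-1}\rangle$ in two ways. Since $H_x$ has finitely many orbits on $G/B$, we can write $g=hg_0\beta$, with $h\in H_x(L)$, $g_0\in G(\bar\F)$ and $\beta\in B(L)$. Let $a$ be the image of $\beta$ in $T(L)$. Since $\eta\in{\cal P}_x$ and $\eta'$ vanishes on $\mathfrak n$,
$$\vartheta=d(b_x(h))+\langle t,a^{-1}da\rangle.$$
By (3), the elements $a^{-1}\partial_ia$ are integral. Therefore
$$d\vartheta(\partial_1,\partial_2)=\langle\partial_1t,a^{-1}\partial_2a\rangle-\langle\partial_2t,a^{-1}\partial_1a\rangle\in\pp.$$
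On the other hand, $Y_i=\partial_ig\,g^{-1}$ lies in $\Lambda$, and
$$d\vartheta(\partial_1,\partial_2)=\langle\partial_1\eta,Y_2\rangle-\langle\partial_2\eta,Y_1\rangle+\langle\eta,[Y_1,Y_2]\rangle.$$
Since $\nu'\in{\cal O}$, there are $Y'_i\in\mathfrak j$ with $\bar g\,\partial_i\nu'=Y'_i\nu$. Then $\partial_i\nu=(\bar Y_i+Y'_i)\nu$, and the last expression reduces to
$$\nu([Y'_1,Y'_2])-\nu([\bar Y_1+Y'_1,\bar Y_2+Y'_2]).$$
Thus $\omega_{\cal O}(\partial_1\nu,\partial_2\nu)=\omega_{\cal O}(\partial_1\nu',\partial_2\nu')$. Now $\nu'=c^*+\bar e$, and $\bar e$ lies in the intersection of a fixed coadjoint orbit of $M$ with the annihilator of $\mathfrak n\cap\mathfrak m$. This intersection is isotropic ([CG] 3.3.7), so the right-hand side is zero. $\square$

Property (I) passes to the fixed points of a diagonalizable group of automorphisms which fixes $c$ and preserves $\s$. Indeed, an invariant linear form which vanishes on the fixed points in $\s$ vanishes on $\s$, and the symplectic forms of the orbits are compatible. In particular the Lie algebra of $S_0$ has property (I) in that of $J_0$.

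\bigskip

In the next lemma and its proof, $J=M\ltimes\mathrm{Heis}(V)$ is any Jacobi group over $k$, with $M$ connected reductive.

\ass{Lemma 3}{Let $S$ be a connected $k$-subgroup of $J$ with $S\cap\Ga=1$, whose Lie algebra $\s$ has property (I). Let $\sigma$ be an irreducible representation of $J(k)$ on which $\Ga(k)$ acts by $\psi$, and $\epsilon$ a character of $S(k)$ trivial on unipotent elements. Then $\dim\Hom_{S(k)}(\sigma,\epsilon)$ is finite.}

Proof. Let $\omega$ be the character of the Heisenberg-Weil representation of $J(k)$. The character of $\sigma$ is $\rho_1\omega$, where $\rho_1$ is an irreducible character of $M(k)$.

We first replace $\rho_1$ by Deligne-Lusztig characters. Suppose that the centre of $M$ is connected. By [Lu] 4.23 and 4.26, the irreducible characters are divided into families of bounded size, each contained in one geometric series, with the following properties. The space of uniform functions is the direct sum of its intersections with the spans of the families. Within a family, the degrees are polynomials in $q$ of the same degree, taken from a finite list. The regular character is uniform ([DL] 7.5). So the function
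$$f=\sum_{\rho'}\frac{\rho'(1)}{\rho_1(1)}\rho',$$
where $\rho'$ runs over the family of $\rho_1$, is uniform and has finite norm. By orthogonality, it is a finite combination of characters $R_T^\zeta$, with finite coefficients. For general $M$, we embed it in a group with connected centre and the same derived group, and we restrict such a function. In both cases $f-\rho_1$ is a non-negative combination of irreducible characters. It therefore suffices to prove
$$(10)\qquad\sum_{s\in S(k)}R_T^\zeta(s)\,\omega(s)\,\epsilon(s)^{-1}=O(q^{\dim S})$$
for every maximal $k$-torus $T$ of $M$ and every character $\zeta$ of $T(k)$.

Let $Q_T^J$ be the restriction of $R_T^\zeta\,\omega$ to the unipotent elements. It does not depend on $\zeta$. For a regular $t\in\mathfrak t^*(k)$, let ${\cal O}$ be the orbit of $c^*+t$, and put
$$\Phi_t(Y)=q^{-\dim{\cal O}/2}\sum_{\nu\in{\cal O}(k)}\psi(\nu(Y)).$$
A semisimple element $s\in J(k)$ is conjugate into $M(k)$. So its connected centralizer $J_s$ is again a Jacobi group, with symplectic space $V^s$. The same holds in $\mathfrak j(k)$. For Jordan decompositions $su$ and $Y_s+Y_n$, we have

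(11) $R_T^\zeta(su)\omega(su)$ is a sum of boundedly many terms $a\,Q_{T'}^{J_s}(u)$, where $|a|=1$ and $a,T'$ do not depend on $u$; likewise $\Phi_t(Y_s+Y_n)$ is such a sum of terms $a\,Q^{J_{Y_s}}_{T'}(\exp Y_n)$; and $\Phi_t(Y_n)=\pm Q_T^J(\exp Y_n)$.

Indeed, each of these functions is the product of a factor coming from $M$ and a factor coming from $V$. For the first factor, (11) is the character formula [DL] 4.2 and its analogue for the Fourier transform of a regular semisimple orbit ([Kaz], [Le] chapter 7). For the second, split $V$ into the fixed space of the semisimple part and its orthogonal $V'$. On $V'$, the Weil character at $su$ is a sign determined by $\det(s-1)$, see [T]. The corresponding factor of $\Phi_t$ is a normalized non-degenerate Gauss sum, determined by $\det(Y_s)$. On the fixed space we only meet unipotent elements. A unipotent $k$-subgroup of the symplectic group fixes a Lagrangian, and the Weil character is then given by Kirillov's formula for the orbit of $c^*$. This proves (11).

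Let $D$ be the largest torus of $S$ which is central in $J$, and put $e(J,S)=\dim S-\dim D$. For a semisimple element $s$ of $S$ or $\s$, let $S_s$ be its connected centralizer in $S$. The pair $(J_s,S_s)$ has property (I). We have
$$(12)\qquad\sum_{s}q^{e(J_s,S_s)}=O(q^{\dim S}),$$
where $s$ runs over the semisimple elements of $S(k)$, or of $\s(k)$. Indeed, over $\bar k$ there are finitely many groups $J_s$ up to conjugation by $S$, and $s$ is central in $J_s$. So the elements $s$ which give one conjugacy class form a set of dimension at most $\dim S-e(J_s,S_s)$.

We now prove, by induction on $\dim J$, that
$$(13)\qquad\sum_{u\in S(k)\text{ unipotent}}Q_T^J(u)=O(q^{e(J,S)}).$$
Choose a regular $t$ which vanishes on the Lie algebra $\mathfrak d$ of $D$. By (I), ${\cal O}\cap\s^\perp$ has dimension at most $\dim{\cal O}/2$. So
$$\sum_{Y\in\s(k)}\Phi_t(Y)=q^{\dim S-\dim{\cal O}/2}\,|({\cal O}\cap\s^\perp)(k)|=O(q^{\dim S}).$$
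Group the terms according to $Y_s$. If $Y_s\notin\mathfrak d$, then $J_{Y_s}\neq J$. By (11), the induction hypothesis and (12), these terms contribute $O(q^{\dim S})$. The terms with $Y_s\in\mathfrak d$ contribute $\pm q^{\dim D}$ times the left-hand side of (13). This proves (13).

Finally, $\epsilon(su)=\epsilon(s)$ for a Jordan decomposition $su$. So (10) follows from (11), (13) and (12). $\square$

We return to the previous notation. By Lemmas 1, 2 and 3, every $m(x)$ is finite. The cuspidality of $\rho$ gives a further constraint.

\ass{Lemma 4}{Suppose $m(x)\neq0$, and let $S$ be as in Lemma 1. Let $N$ be a connected $k$-subgroup of $J_0$ which contains $S_0\bar Z$ and normalizes $S_0$. Then every $k$-homomorphism $\mu:N\to{\mathbb G}_m$ which is trivial on $S_0\bar Z$ is trivial.}

Proof. Let $g\in N(k)$ be such that $\mathrm{trace}\,\bar\tau(g)\neq0$, and let $m$ be its image in $M_0(k)$. Then $\mathrm{trace}\,\rho(m)\neq0$. Consider the maximal split central torus of the connected centralizer of $m_s$. If it were larger than $\bar Z$, this centralizer would lie in the Levi factor of a proper parabolic $k$-subgroup, with unipotent radical $U$. All elements of $mU(k)$ would be conjugate to $m$, and the cuspidal character would vanish at $m$. So this torus is $\bar Z$. It follows that the Zariski closure of the group generated by $g_s$ has its maximal split subtorus in $\bar Z$. Hence $\mu(g)$ has finite order. This order is an internal function of $g$, so it divides an ordinary integer $\ell$ independent of $g$.

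The connected group $N$ acts on the reductive quotient of $S_0$ through its adjoint group. So, in this quotient, the commutators of $N(k)$ with $S_0(k)$ come from rational points of the simply connected cover, which are generated by unipotent elements. Thus $N(k)$ fixes $\epsilon$ and acts on the $\epsilon$-isotypic subspace $A$ of $\bar\tau$. This space is non-zero by Lemma 1 and has finite dimension by Lemma 3. Its character at $g$ is a combination of traces of $\bar\tau$ on $gS_0(k)$. So it is supported on the kernel $N'$ of $\mu^\ell$ in $N(k)$. This character has norm at least $1$, which gives $[N(k):N']\leq(\dim A)^2$. If $\mu$ were non-trivial, $\mu(N(k))$ would have finite index in $k^\times$, and $[N(k):N']$ would be infinite. $\square$

\bigskip

We now locate the points $x$ with $m(x)\neq0$. Over $\bar\F$, the local structure theorem [BLV] gives a parabolic subgroup $P=LU$ such that $PH$ is open and $L_{der}\subset P\cap H\subset L$. Let $r$ be the dimension of the torus $L/(P\cap H)$. Let $\mathfrak a\subset\mathfrak l^*$ be the span of its characters. Since $X$ is quasi-affine, a general element $t\in\mathfrak a$ has centralizer $L$ ([Kn] Lemma 3.1). We have $\dim X=r+\dim U$.

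The form $b$ vanishes on the Lie algebra of the reductive group $P\cap H$. So there is a unique $\eta_t\in\mathfrak g^*$ which is $b$ on $\mathfrak h$ and $t$ on $\mathrm{Lie}(P)$. For general $t$, it is conjugate to $t$ under $U$, and its stabilizer in $H$ is $P\cap H$. Its $H$-orbit then has dimension $\dim U$. Hence these orbits fill a dense subset of $\{\eta;\ \eta_{|\mathfrak h}=b\}$. By conjugation we obtain dense open subsets ${\cal P}^\circ_x\subset{\cal P}_x$, depending $G$-equivariantly on $x$, with the following properties.

(14) An element $\eta\in{\cal P}_x^\circ$ is conjugate to an element of $\mathfrak a$ with centralizer $L$. The group $G_\eta\cap H_x$ contains the derived group of $G_\eta$, with a quotient of dimension $r$. The points $x'$ such that $\eta\in{\cal P}^\circ_{x'}$ form finitely many $G_\eta$-orbits.

Let $\F_0\subset\bar\F$ be the algebraic closure of a countable subfield of $\F$. We choose it so that it contains a uniformizer, and so that $G$, $H$, $b$, $T$, $\xi$, ${\cal K}$, $\mathfrak L$ and the family ${\cal P}^\circ$ are defined over $\F_0$ or its valuation ring.

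\ass{Lemma 5}{Suppose $m(x)\neq0$. Then $Kx$ contains a point $x'\in T(\bar\F)X(\F_0)$ such that $\mathfrak t\cap(\s_{x'}+\bar kc)$ is spanned by the cocharacters of $T\cap H_{x'}$.}

Proof. Let $\eta$ be a Gauss point of the affine space ${\cal P}_x\cap(\xi+\Lambda^*)$. It lies in ${\cal P}^\circ_x$, and its reduction $\nu$ is the generic point of $\s_x^\perp\cap\mathfrak j_1^*$. Write $\eta=g(\xi+e)$ as in (9), and put $t=(\xi+e)_{|\mathfrak t}$. By (14), $t$ lies in a subspace $\mathfrak a'\subset\mathfrak t^*$ conjugate to $\mathfrak a$. The roots of $G_t$ are those whose coroots vanish on $\mathfrak a'$.

On ${\cal P}_x$, the form $\eta([\cdot,\cdot])$ has rank at most $2\dim U$, and the rank cannot increase under reduction. So the orbits which meet $\s_x^\perp\cap\mathfrak j^*_1$ have dimension at most $2\dim U$. By Lemma 2, they meet it in dimension at most $\dim U$. There are finitely many orbits of $M$ with a given semisimple part. Therefore the reduction of $t-\xi$ has transcendence degree at least $\dim X-\dim U=r$ over $\bar k$. In other words, $t$ is a Gauss point of $\mathfrak a'\cap(\xi+\mathfrak t^*(\oo))$.

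In particular, $t(\alpha^\vee)$ is a unit for each root of $M$ which is not a root of $G_t$. Conjugating by integral points of the root groups of $M$, we remove the components of $e$ along these roots. Since $\eta$ is semisimple, we then have $\eta=gt$. Put $x'=g^{-1}x$. For a derivation $\partial$ over $\bar k$, the form $\bar g^{-1}\partial\nu$ vanishes on $\s_{x'}$ and on $c$, and its restriction to $\mathfrak t$ is $\partial\,\overline{(t-\xi)}$. These restrictions span a space of dimension $r$. So $t$ has the following property: there is $x'\in Kx$ such that $t\in{\cal P}_{x'}^\circ$ and the intersection of $\mathfrak t$ with the span of $\s_{x'}$ and $c$ has codimension at least $r$ in $\mathfrak t$.

This is a first-order property. So it holds for all $t\in\mathfrak a'\cap(\xi+\mathfrak t^*(\oo))$ over $\bar\F$ whose reduction avoids a hypersurface. This affine space is defined over $\F_0$, whose residue field is infinite. We can thus take $t$ over $\F_0$. By (14), $x'$ lies in one of finitely many $G_t$-orbits. Each is a $T$-orbit and has a point over $\F_0$. Finally, $T\cap H_{x'}$ has codimension $r$ in $T$, and its cocharacters lie in $\s_{x'}+\bar kc$. The equality follows by dimension. $\square$

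\ass{Lemma 6}{Suppose $m(x)\neq0$. Then $Kx$ meets $Z(\F)X(\F_0)$.}

Proof. The group $\val(\F^\times)$ maps onto the ${\mathbb Q}$-vector space $\val(\bar\F^\times)/\val(\F_0^\times)$, by euclidean division. After moving the point $x'$ of Lemma 5 by $T(\oo)$, we can therefore write
$$x'=\lambda_1(z_1)\cdots\lambda_m(z_m)\,x_0,$$
where $x_0\in X(\F_0)$, $\lambda_i\in X_*(T)$, and the $z_i\in\F^\times$ have linearly independent valuations modulo $\val(\F_0^\times)$. Suppose that all $\lambda_i$ lie in the rational span of the cocharacters of $Z$ and of $T\cap H_{x'}=T\cap H_{x_0}$. Each $z_i$ is an $N$-th power in $\F^\times$, for any given $N$, up to a unit and a finite power of the uniformizer. So $x'\in T(\oo)Z(\F)X(\F_0)$, and we are done.

Suppose on the contrary that $\lambda_1$ is not in this span. By Lemma 5,
$$(15)\qquad d\lambda_1\notin\s_{x'}+\mathrm{Lie}(\bar Z)+\bar kc.$$
We shall contradict Lemma 4.

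First, $\lambda_1$ normalizes $\s_{x'}$. Indeed, let $w$ be a Pl\"ucker vector over $\F_0$ of the subspace $\{Y-b_{x_0}(Y)c;\ Y\in\mathfrak h_{x_0}\}$. Decompose it as $\sum_\beta w_\beta$ according to the weights of $T$. The corresponding vector for $x'$ is $\sum_\beta\prod_iz_i^{\langle\beta,\lambda_i\rangle}w_\beta$. The lattice $\mathfrak L$ has a basis of weight vectors over $\F_0$. So the Pl\"ucker vector of $\s_{x'}$ is obtained by keeping the terms of least valuation with respect to $\mathfrak L$. By the independence of the $\val(z_i)$, these terms all have the same $\langle\beta,\lambda_1\rangle$. So this vector is an eigenvector of $\lambda_1$.

Write $x=gx'$ with $g\in K$, and put $\lambda=\bar g\lambda_1\bar g^{-1}$. This cocharacter of $J$ normalizes the group $S$ of Lemma 1. We claim that

(16) $d\lambda$ is Galois-invariant modulo $\s_x+\bar kc$.

Let $\F_1$ be the algebraic closure of $\F_0(z_1,\dots,z_m)$ in $\bar\F$, and let $\partial=z_1\,\partial/\partial z_1$. The valuation on $\F_0(z_1,\dots,z_m)$ is monomial, so (3) applies to $\partial$. The fields $\F_1$ and $\F_0$ have the same residue field, so $\partial$ maps $\oo\cap\F_1$ into $\pp$. Let $\sigma\in\mathrm{Gal}(\bar\F/\F)$. The point
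$$\sigma x'=(\sigma\lambda_1)(z_1)\cdots(\sigma\lambda_m)(z_m)\,\sigma x_0$$
is defined over $\F_1$ and equals $\sigma(g)^{-1}gx'$. By Robinson's theorem, $\sigma x'=g_1x'$ for some $g_1\in K\cap G(\F_1)$. Then $g_1=\sigma(g)^{-1}gh$ with $h\in K\cap H_{x'}(\bar\F)$. Every component of the special fibre of the closure of $H_{x'}$ in ${\cal K}$ contains the reduction of a point over $\F_1$. So we can choose $g_1$ such that $\bar h$ lies in the identity component. Then $\bar h$ fixes $d\lambda_1$ modulo $\s_{x'}+\bar kc$, because $\lambda_1$ normalizes that component. Applying $\partial$ to $\sigma x'=g_1x'$, we get
$$\sigma(d\lambda_1)-\Ad(g_1)d\lambda_1-\partial g_1\,g_1^{-1}\in\mathfrak h_{\sigma x'}.$$
The first two terms lie in $\Lambda$ and the third in $\pp\Lambda$. We conjugate by $\sigma(g)$ and reduce. This gives (16).

By (16), the connected group $N=\lambda({\mathbb G}_m)S\bar Z\Ga$ is Galois-stable. By (15), $N/S\bar Z\Ga$ is a torus of dimension one, and by (16) the Galois group acts trivially on its characters. Inertia acts through a finite group, so $N_0$ maps onto this torus. Thus $N_0$ contains $S_0\bar Z$, normalizes $S_0$, and has a non-trivial $k$-homomorphism to ${\mathbb G}_m$ which is trivial on $S_0\bar Z$. This contradicts Lemma 4. $\square$

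\bigskip

It remains to count rational orbits. Fix $x\in X(\F)$ and a finite Galois extension $E'\supset E$ of $\F$, with group $\Gamma$. Let ${\cal H}$ be the closure of $H_x$ in ${\cal K}$. The orbits of $K\cap G(\F)$ on the rational points of $(K\cap G(E'))x$ inject into $H^1(\Gamma,K\cap H_x(E'))$. The kernel of reduction is a pro-$p$ group, so this set injects into $H^1(\Gamma,{\cal H}(k'))$, where $k'$ is the residue field of $E'$. By restriction of scalars, ${\cal H}(k')$ is the group of points of a linear group over $k$ on which $\Gamma$ acts algebraically. As $k$ has characteristic zero, the variety of cocycles has finitely many geometric orbits. By (1), the cohomology set is finite.

There are countably many fields $E'$, and $K^0$ has finite index in $K\cap G(\F)$. So the rational points of a $K$-orbit form countably many $K^0$-orbits. The set $X(\F_0)$ is countable. By Lemma 6, the double cosets in (7) for which $m(x)\neq0$ form a countable set. This set is internal, hence finite. Each $m(x)$ is finite, so the sum in (7) is finite. Theorem 1' is proved. $\square$

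\bigskip

{\bf Remark.} Some restriction on the residue characteristic is necessary. Take $G=Spin(3)=SL_2$ and $H=Spin(2)$, the split torus. The group $H(F)$ has $[F^\times:F^{\times2}]$ open orbits on the projective line, and this number is the multiplicity of a general unramified principal series. It is unbounded over the finite extensions of ${\mathbb Q}_2$, and infinite in characteristic $2$.

{\bf Remark.} The proof gives no value for $C$. The conjecture in [AA2] also has a version for groups of integral points, which is not treated here.

\bigskip

{\bf References}

[AA1] A. Aizenbud, N. Avni: {\it Bounds on multiplicities of spherical spaces over finite fields}, arXiv 1609.07456

[AA2] A. Aizenbud, N. Avni: {\it Bounds on multiplicities of symmetric pairs of finite groups}, arXiv 2202.12217

[AG] A. Aizenbud, D. Gourevitch: {\it Finite multiplicities beyond spherical spaces}, arXiv 2109.00204

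[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann: {\it Multiplicity one theorems}, Ann. of Math. 172 (2010)

[BLV] M. Brion, D. Luna, T. Vust: {\it Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986)

[BS] A. Borel, J.-P. Serre: {\it Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964)

[CG] N. Chriss, V. Ginzburg: {\it Representation theory and complex geometry}, Birkh\"auser (1997)

[Da] S. Dagan: {\it Bound on multiplicities of symmetric pairs over $p$-adic fields}, arXiv 2508.19738

[De] P. Delorme: {\it Constant term of smooth $H_\psi$-spherical functions on a reductive $p$-adic group}, Trans. Amer. Math. Soc. 362 (2010)

[DL] P. Deligne, G. Lusztig: {\it Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976)

[F] J. Fintzen: {\it Types for tame $p$-adic groups}, Ann. of Math. 193 (2021)

[HM] J. Hakim, F. Murnaghan: {\it Distinguished tame supercuspidal representations}, Int. Math. Res. Papers (2008)

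[Kal] T. Kaletha: {\it Regular supercuspidal representations}, J. Amer. Math. Soc. 32 (2019)

[Kaz] D. Kazhdan: {\it Proof of Springer's hypothesis}, Israel J. Math. 28 (1977)

[Kn] F. Knop: {\it The asymptotic behavior of invariant collective motion}, Invent. Math. 116 (1994)

[KO] T. Kobayashi, T. Oshima: {\it Finite multiplicity theorems for induction and restriction}, Adv. Math. 248 (2013)

[Le] E. Letellier: {\it Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. 1859 (2005)

[Lu] G. Lusztig: {\it Characters of reductive groups over a finite field}, Ann. of Math. Studies 107 (1984)

[R] M. Reeder: {\it On the restriction of Deligne-Lusztig characters}, J. Amer. Math. Soc. 20 (2007)

[S] S. Shechter: {\it Bounds on multiplicities of spherical spaces over finite fields -- the general case}, arXiv 1912.03694

[SGA3] M. Demazure, A. Grothendieck: {\it Sch\'emas en groupes II}, Lecture Notes in Math. 152 (1970)

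[SV] Y. Sakellaridis, A. Venkatesh: {\it Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017)

[T] T. Thomas: {\it The character of the Weil representation}, J. London Math. Soc. 77 (2008)

[W] J.-L. Waldspurger: {\it Une variante d'un r\'esultat de Aizenbud, Gourevitch, Rallis et Schiffmann}, Ast\'erisque 346 (2012)

[Y] J.-K. Yu: {\it Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001)

\end{document}
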